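\documentclass[11pt,twoside]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\cZ{\mathcal{Z}}
\def\cO{\mathcal{O}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}

\title{On runs of quadratic residues in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it\small
We prove that any $V$ consecutive runs of quadratic residues and non--residues modulo a prime $p$ have total length $O((pV)^{1/4}+V)$, up to logarithmic factors. The method of Burgess gives $p^{1/4}V^{1/2}$ in place of the first term. It follows that for large $p$ every interval of length $p^{151/456}\log^6p$ contains two consecutive residues and two consecutive non--residues. The previous exponent was $11/24$ (Burgess, 1963), and the new one is less than $1/3$.
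}

\section{Introduction}

Let $p$ be an odd prime, and let $\mathcal{R}$ and $\mathcal{N}$ be the sets of quadratic residues and non--residues in $\F_p$. An interval $I\subseteq\F_p$ breaks up into {\it runs}, that is, maximal subintervals on which the Legendre symbol is constant. Write $V(I)$ for the number of runs. A random sequence of signs has about $|I|/2$ runs, and the Weil bound shows that so does the Legendre symbol when $|I|$ is much larger than $\sqrt p\log p$. We are interested in shorter intervals, placed anywhere in $\F_p$. (Near the origin one can use multiplicativity and zero--free regions of $L$--functions, see \cite{Hildebrand}, \cite{QRH}, and much more is known.)

Vinogradov conjectured that every run has length $O_\eps(p^\eps)$. The record for the length $d(p)$ of the longest run is the estimate of Burgess \cite{Burgess_note}
\begin{equation}\label{f:Burgess}
 d(p)\ll p^{1/4}\log p\,.
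\end{equation}
More generally, put
\[
 S(h,V)=\max\{S ~:~ \mbox{there are disjoint intervals } I_1,\dots,I_S,\ |I_j|=h,\ V(I_j)\le V\}\,.
\]
The quantity $S(h,1)$ was studied by Friedlander and Iwaniec \cite{FI}, Heath--Brown \cite{HB}, Shao \cite{Shao} and Shkredov, whose result \cite[Theorem 1]{Sh} gives $S(h,1)\ll h^{-2}\sqrt p\log^5p$ for $h\ge2\log p$. Cutting each interval into $2V$ equal pieces, one deduces that for $h\ge 8V\log p$
\begin{equation}\label{f:old}
 S(h,V)\ll\frac{V\sqrt p\cdot\log^5p}{h^2}\,.
\end{equation}
In particular, an interval of length $h\le\sqrt p$ contains at least $h^2/\sqrt p$ runs, up to logarithms. A bound of this shape goes back to Burgess \cite{Burgess_pol}. In the same paper he showed that any interval of length $p^{11/24}\log^{O(1)}p$ contains two consecutive residues and two consecutive non--residues. Another proof, with the same exponent, is given in \cite[Section 5]{Sh}, where the problem of understanding the runs inside a given interval is raised.

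Our main result replaces $V$ by $\sqrt V$ in \eqref{f:old}, and hence $h^2/\sqrt p$ by its square. It holds for the runs of any non--principal character. Put
\[
 \mu(h)=\min\left\{\frac{h}{\log^5p}\,,\ \frac{h^4}{p\log^{15}p}\right\}\,.
\]

\begin{theorem}\label{t:main}
Let $\chi$ be a non--principal character modulo a prime $p$, and let $h,V$ be positive integers with $2^{14}V\log^5p\le h\le\sqrt p$. Then
\begin{equation}\label{f:main}
 S(h,V)\ll\frac{\sqrt{pV}\cdot\log^{15/2}p}{h^2}\,.
\end{equation}
Moreover, every interval $I\subseteq\F_p$ satisfies
\begin{equation}\label{f:runs}
 V(I)\gg\mu(|I|)\,.
\end{equation}
The implied constants are absolute.
\end{theorem}

Estimate \eqref{f:runs} says that $V$ consecutive runs have total length
\[
 O\left((pV)^{1/4}\log^{15/4}p+V\log^5p\right)\,.
\]
For $V=1$ this is slightly weaker than \eqref{f:Burgess}, which we do not improve. The saving is a power of $p$ as soon as $V$ is, and it lowers the exponent $11/24=0.458\dots$ to $151/456=0.331\dots$

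\begin{theorem}\label{t:pairs}
Let $p$ be a sufficiently large prime. Then every interval of length
\[
 h\ge p^{151/456}\log^6p
\]
in $\F_p$ contains two consecutive quadratic residues and two consecutive quadratic non--residues. The number of pairs of each kind is $\gg\mu(h)$.
\end{theorem}

In the proofs of \eqref{f:Burgess} and \eqref{f:old} the Weil bound is used to show that at most $p^{1/2+o(1)}$ points begin a long run. We need a count which is smaller than $\sqrt p$ and which tolerates many changes of value.

\begin{theorem}\label{t:count}
Let $\chi$ be a non--principal character modulo a prime $p$, and let $V,K$ be positive integers with $V\le\sqrt p$ and $2^{11}V\log^5p\le K\le p$. Then
\begin{equation}\label{f:count}
 |\{b\in\F_p ~:~ V(\{b,b+1,\dots,b+K-1\})\le V\}|\ll\sqrt{p/V}\cdot\log^{3/2}p\,.
\end{equation}
\end{theorem}

The proof of Theorem \ref{t:count} is a form of Stepanov's method \cite{Stepanov}. It builds on the recent paper of Cochrane \cite{Cochrane}, who improved the square--root bound of Hanson and Petridis \cite{HP} by showing that $A+B\subseteq\mathcal{R}$ implies $\min\{|A|,|B|\}\ll p^{2/5}$. His key observation is that the derivatives of a product of two shifted powers, multiplied by polynomials in the shifts, span an unexpectedly small space. We use this observation and several of his further steps, which are indicated in Section \ref{sec:algebra}. Our set of shifts may be very small, so we take about $\log p$ factors instead of two and argue by induction on their number. The changes of value are removed by an error--locating polynomial, as in the decoding algorithm of Welch and Berlekamp \cite{WB}. Theorem \ref{t:main} comes from combining \eqref{f:count} with the dilations of Burgess. The point is that an interval with $V$ runs admits dilations only up to $h/V$. This leaves $V$ shifts, which are of no use to the Weil bound but save a factor $\sqrt V$ in \eqref{f:count}.

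Section \ref{sec:def} fixes the notation. In Section \ref{sec:proof} we derive Theorems \ref{t:main} and \ref{t:pairs} from Theorem \ref{t:count}, together with a bound for character sums with polynomials. Theorem \ref{t:count} is proved in Section \ref{sec:algebra}.

\section{Definitions}\label{sec:def}

An {\it interval} of length $h\le p$ is a sequence $s,s+1,\dots,s+h-1$ in $\F_p$. The letter $\chi$ denotes a non--principal multiplicative character, and $\chi(0)=0$. A {\it change} in an interval $I$ is a pair of neighbouring terms $x,x+1$ of $I$ with $\chi(x)\ne\chi(x+1)$. Thus $I$ has $V(I)-1$ changes.

For $X\subseteq\F_p$ and $Q\subseteq\F_p^*$ let $X/Q=\{x/q : x\in X,\ q\in Q\}$. Write $e(x)=e^{2\pi ix/p}$ and $\widehat F(\rho)=\sum_xF(x)e(-\rho x)$ for $F:\F_p\to\mathbb{C}$. The falling factorial is $(u)_r=u(u-1)\cdots(u-r+1)$, with $(u)_0=1$.

Apart from Chebyshev's estimates for primes, the only result we quote is the Burgess inequality, see \cite[Section 12.4]{IK}: for any interval $I$ and any integer $r\ge1$
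\begin{equation}\label{f:Burgess_sum}
 \sum_{x\in I}\chi(x)\ll_r|I|^{1-1/r}p^{(r+1)/4r^2}\log p\,.
\end{equation}

Logarithms are binary, and $L=\log p$. The constants in $\ll$, $\gg$ and $O(\cdot)$ are absolute unless a subscript says otherwise. We assume throughout that $p$ is large, since Theorems \ref{t:main} and \ref{t:count} are trivial for bounded $p$.

\section{The proof of the main result}\label{sec:proof}

We begin with a lower bound for ratio sets. It follows from the energy estimate \cite[Lemma 3]{Sh}, see also \cite{BKS}, \cite{Shao}. We include a short proof.

\begin{lemma}\label{l:ratio}
Let $2\le R\le H\le\sqrt p$, let $X\subseteq\F_p$ be a union of intervals of length $H$, and let $Q$ be the set of primes in $(R/2,R]$. Then
\[
 |X/Q|\gg\min\{p,\ R|X|/L\}\,.
\]
\end{lemma}

\begin{proof}
Put $n=\lceil p/4H\rceil$ and $\beta(x)=(np)^{-1}|\sum_{j=0}^{n-1}e(jx)|^2$. Then $\sum_x\beta(x)=1$, the function $\widehat\beta$ is supported on $|\xi|<p/4H$, and $\beta(x)\ge n/2p\ge1/8H$ for $|x|\le H$. Hence $F(x)=\sum_{y\in X}\beta(x-y)$ satisfies $0\le F\le1$, $\sum_xF(x)=|X|$, and $F\ge1/8$ on $X$.

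Let $G(x)=\sum_{q\in Q}F(qx)$, so that $\widehat G(\rho)=\sum_q\widehat F(\rho/q)$. Suppose that $0<|\rho|<p/2$ and $\widehat F(\rho/q)\ne0$. Then $\rho\equiv q\xi \pmod p$ with $|q\xi|<p/4$, so $q$ divides the integer $\rho$. As $q\ge\sqrt R$, there are at most $2L/\log R$ such primes. The Cauchy--Schwarz inequality and the Parseval identity give
\[
 \sum_xG(x)^2\le\frac{|Q|^2|X|^2}{p}+\frac{2L}{\log R}\,|Q||X|\,.
\]
On the other hand, $\sum_{x\in X/Q}G(x)\ge|Q||X|/8$. We finish by the Cauchy--Schwarz inequality and the bound $|Q|\gg R/\log R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $I_1,\dots,I_S$ be disjoint intervals of length $h$ with $V(I_j)\le V$. Put
\[
 K=\lceil2^{11}VL^5\rceil\,,\qquad H=\lfloor h/2\rfloor\,,\qquad R=H/K\,.
\]
Our assumption on $h$ gives $R\ge2$. Let $X$ consist of the first $H$ terms of each $I_j$, and let $Q$ be as in Lemma \ref{l:ratio}.

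Take $n\in X\cap I_j$ and $q\in Q$. The points $n+qi$, $0\le i<K$, form a subsequence of $I_j$, and $\chi(n+qi)=\chi(q)\chi(n/q+i)$. Passing to a subsequence cannot increase the number of runs. Hence $n/q$ belongs to the set counted in \eqref{f:count}. By Lemma \ref{l:ratio} and Theorem \ref{t:count},
\[
 \min\left\{p,\ \frac{SH^2}{KL}\right\}\ll|X/Q|\ll L^{3/2}\sqrt{p/V}\,.
\]
For large $p$ the minimum must be the second term, and \eqref{f:main} follows.

Now let $I$ be an interval of length $h\le\sqrt p$ and $V=V(I)$. Either $h<2^{14}VL^5$, or \eqref{f:main} applies with $S(h,V)\ge1$. In both cases $V\gg\mu(h)$. If $h>\sqrt p$, then $I$ contains at least $h/(2\sqrt p)$ disjoint intervals of length $\lfloor\sqrt p\rfloor$. Each of them has $\gg\sqrt p/L^5$ changes, so $V(I)\gg h/L^5$.
\end{proof}

In the rest of this section $\chi$ is the Legendre symbol. The next result should be compared with \cite[Corollary 5]{Sh} and \cite{Burgess_pol}, where the right--hand side is about $hp^{-1/4}$ and $h^2p^{-1/2}$, respectively.

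\begin{corollary}\label{c:pol}
Let $f(x)=(x+a_1)\cdots(x+a_n)$, where $a_1,\dots,a_n$ are distinct integers, and let $p$ be large in terms of $f$. Then for any interval $I$ of length $h\ge p^{1/4}L^4$
\[
 h-\Big|\sum_{x\in I}\chi(f(x))\Big|\gg_f\mu(h)\,.
\]
\end{corollary}

\begin{proof}
Shifting $I$, we may assume that $\min a_i=0$. Denote the left--hand side by $W$, and let $u:\F_p\to\F_2$ be the indicator function of $\mathcal{N}$. Then $\sum_iu(x+a_i)$ takes the same value for all but at most $W$ points $x\in I$. The polynomial $(1+z)\sum_iz^{a_i}\in\F_2[z]$ has constant term $1$, so it divides $1+z^T$ for some $T\ge1$ depending only on $f$. Letting $z$ act as the shift by one, we find that $u(x+T)=u(x)$ for all but $O_f(W+1)$ points $x\in I$.

Take a progression with step $T$ and length $\lfloor h/T\rfloor$ in $I$ and divide it by $T$. The result is an interval with $O_f(W+1)$ runs. Thus $W+1\gg_f\mu(h)$ by \eqref{f:runs}. Since $\mu(h)\ge L$, the term $1$ can be dropped.
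\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pairs}]
Let $I$ be the interval and $\eps=\pm1$. Let $P_\eps$ be the number of neighbouring pairs $x,x+1$ in $I$ with $\chi(x)=\chi(x+1)=\eps$. Expanding $(1+\eps\chi(x))(1+\eps\chi(x+1))$, we get
\[
 4P_\eps=\Big(h+\sum_{x\in I}\chi(x(x+1))\Big)+2\eps\sum_{x\in I}\chi(x)+O(1)\,.
\]
The expression in brackets is $\gg\mu(h)$ by Corollary \ref{c:pol}. By \eqref{f:Burgess_sum} with $r=6$, the remaining terms are $O(E)$, where $E=h^{5/6}p^{7/144}L$. For $h\ge p^{151/456}L^6$ and large $p$ we have
\[
 \frac{\mu(h)}{E}=\min\left\{\frac{h^{1/6}}{p^{7/144}L^6}\,,\ \frac{h^{19/6}}{p^{151/144}L^{16}}\right\}\ge L^3\,.
\]
Hence $P_\eps\gg\mu(h)$.
\end{proof}

\section{Algebraic considerations}\label{sec:algebra}

To prove Theorem \ref{t:count} we construct a determinant which is a polynomial in $x$ and has a zero of high order at each point to be counted. Lemma \ref{l:small} bounds its size, and hence its degree. Lemmas \ref{l:Wronskian}--\ref{l:indep} show that it is not identically zero.

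Let $\kappa\ge2$ be the order of $\chi$. Put
\[
 t=\lfloor\kappa/2\rfloor\cdot\frac{p-1}{\kappa}\,,\qquad \varphi(x)=x^t(x+1)^{p-1-t}\,.
\]
Both exponents lie in $[p/4,3p/4]$. If $\chi(b)=\chi(b+1)$, then $b\ne0,-1$ and $b/(b+1)$ lies in the kernel of $\chi$, whose order divides $t$. Thus
\begin{equation}\label{f:phi}
 \chi(b)=\chi(b+1)\quad\Longrightarrow\quad\varphi(b)=1\,.
\end{equation}

Let $\ell,d\ge2$ be integers, to be chosen at the end, and put
\begin{equation}\label{f:param}
 D=16\ell^2d\,,\qquad k=2^{10}\ell^2D\,,\qquad J=2^\ell d\,,\qquad M=2^{\ell+2}D=64\ell^2J\,.
\end{equation}
We assume that
\begin{equation}\label{cond:param}
 32\ell^2M\le p\,,\qquad 2\ell k\le p\,.
\end{equation}
Split $\{0,2,\dots,2\ell k-2\}\subset\F_p$ into sets $A_1,\dots,A_\ell$ of size $k$, and let $\Gamma_j=A_1\times\dots\times A_j$.

Let $x,y_1,\dots,y_\ell$ be indeterminates, $\K=\F_p(x)$ and $\partial=\partial/\partial x$. Define
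\[
 w_j=\prod_{i=1}^j\varphi(x+y_i)^{-1}\,,\qquad f_j=\prod_{i=1}^j(x+y_i)(x+y_i+1)\,.
\]
For $j=\ell$ we write simply $w$, $f$ and $\Gamma$. To {\it evaluate} a function at a point of $\Gamma_j$ means to substitute this point for $(y_1,\dots,y_j)$. The value lies in $\K$, and evaluation commutes with $\partial$.

We record three elementary facts.

\smallskip
\noindent (a) One has $f_j\,\partial w_j=g_jw_j$, where $g_j$ is a polynomial of degree at most $2j$ in $x$ and at most $2$ in each $y_i$.

\smallskip
\noindent (b) For $0\le r\le m$ the function $f_j^m\,\partial^rw_j/w_j$ is a polynomial of degree at most $2\ell m$ in $x$ and at most $2m$ in each $y_i$. Indeed, the functions $P_r=f_j^r\,\partial^rw_j/w_j$ satisfy $P_0=1$ and $P_{r+1}=f_j\,\partial P_r+(g_j-r\,\partial f_j)P_r$.

\smallskip
\noindent (c) Let $\pi$ be one of the linear factors $x+y_i$, $x+y_i+1$ of $f$. If $F\in\K(y_1,\dots,y_\ell)$ has a pole of order $n$ along $\pi$, and $0<n<p$, then $\partial F$ has a pole of order $n+1$. This is because $\partial\pi=1$.

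\smallskip
Let $\cP_n$ be the space of polynomials in $\K[y_1,\dots,y_\ell]$ of degree less than $n$ in each variable. Put
\[
 \cU(n,m)=\sum_{r=0}^{m-1}\cP_n\,\partial^rw\,,\qquad \eta(n)=n^\ell-(n-2)^\ell\le2\ell n^{\ell-1}\quad(n\ge2)\,.
\]
Note that $\eta(n)$ is the codimension of $f\cP_{n-2}$ in $\cP_n$. The first lemma is Cochrane's observation \cite[Section 3.2]{Cochrane} in our setting.

\begin{lemma}\label{l:small}
For $n\ge2$ one has $\dim_\K\cU(n,m)\le n^\ell+m\,\eta(n)$.
\end{lemma}

\begin{proof}
Let $r\ge1$. Differentiating the identity (a) $r-1$ times, we obtain $f\,\partial^rw\in\cU(3,r)$. Hence $f\cP_{n-2}\,\partial^rw\subseteq\cU(n,r)$. So the dimension grows by at most $\eta(n)$ in passing from $\cU(n,r)$ to $\cU(n,r+1)$.
\end{proof}

The next lemma is a case of the multiplicity bound of Guruswami and Kopparty \cite{GK}, in the form used in \cite[Section 4.3]{Cochrane}.

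\begin{lemma}\label{l:Wronskian}
Let $G\in\F_p[x,y]$ be non--zero, $\deg_yG<D$ and $\deg_xG<T\le p$. Let $n\ge D$, and suppose that $(x+a)^n$ divides $G(x,a)$ for $k$ distinct values $a\in\F_p$. Then $(k-D)(n-D)<DT$.
\end{lemma}

\begin{proof}
The coefficients of $G$ as a polynomial in $y$ span an $\F_p$--space of dimension at most $D$. Choose a basis of monic polynomials with distinct degrees. Its Wronskian has degree less than $DT$. It is non--zero, because its leading coefficient is the Vandermonde determinant of these degrees, which are distinct modulo $p$. For at least $k-D$ of the given values $a$ we have $G(x,a)\ne0$. Including $G(x,a)$ in a basis changes the Wronskian by a constant factor and shows that it is divisible by $(x+a)^{n-D}$.
\end{proof}

Now we show that $\cU(D,M)$ remains large after evaluation on $\Gamma$. Each new factor doubles the number of independent derivatives. The expansion at a pole and the interpolation in Step 2 are adapted from \cite[Sections 4.1 and 4.2]{Cochrane}.

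\begin{lemma}\label{l:growth}
The image of $\cU(D,M)$ in $\K^\Gamma$ has dimension at least $MD^{\ell-1}/2$ over $\K$.
\end{lemma}

\begin{proof}
Put $m_j=2^{j+2}D$. For $j=1,\dots,\ell$ we construct a set $\Omega_j$ of monomials in $y_2,\dots,y_j$, of degree less than $D$ in each variable, such that
\[
 |\Omega_j|\ge\left(1-\frac1{2\ell}\right)^{j-1}D^{j-1}
\]
and the functions $\omega\,\partial^rw_j$ with $\omega\in\Omega_j$, $0\le r<m_j$, evaluated on $\Gamma_j$, are linearly independent over $\K$. The case $j=\ell$ gives the lemma.

Take $\Omega_1=\{1\}$. A non--trivial $\K$--linear combination $F$ of the functions $\partial^rw_1$, $r<m_1$, is non--zero by (c). By (b), $f_1^{m_1}F/w_1$ is a polynomial in $y_1$ of degree at most $16D<k$. Hence $F$ does not vanish on all of $A_1$.

Let $j\ge2$. Write $m=m_{j-1}$, $\Omega=\Omega_{j-1}$, $n=|\Omega|$, and let $\Omega^*$ be the set of the $nD$ monomials $\omega y_j^i$, where $\omega\in\Omega$ and $0\le i<D$. By a {\it relation} we mean a tuple $(c_r)_{0\le r<4m}$ of elements of the $\K$--span of $\Omega^*$ such that
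\[
 \sum_rc_r\,\partial^rw_j=0\quad\mbox{ on }\Gamma_j\,.
\]
Its {\it order} is the largest $r$ with $c_r\ne0$, and this $c_r$ is its {\it leading coefficient}. Let $\cZ$ be the $\K$--space of all relations. Put $T=64\ell^2m$, so that $T\le p$ by \eqref{cond:param}. Let $\cZ_T$ be the $\F_p$--space of relations in which all $c_r$ are polynomials of degree less than $T$ in $x$. We estimate its dimension from both sides.

\smallskip
{\it Step 1. The lower bound.}
The space $\cZ$ is defined by $4mnD-\dim_\K\cZ$ linear equations in $4mnD$ unknowns, each equation coming from a point of $\Gamma_j$. By (b) we can scale these equations so that their coefficients are polynomials of degree at most $8\ell m$. For unknowns of degree less than $T$, each equation amounts to at most $T+8\ell m$ conditions over $\F_p$. Therefore
\begin{equation}\label{f:lower}
 \dim_{\F_p}\cZ_T\ge T\dim_\K\cZ-32\ell m^2nD\,.
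\end{equation}

\smallskip
{\it Step 2. The upper bound.}
Let $\cZ_T(s)$ consist of the relations in $\cZ_T$ with $c_r=0$ for all $r>s$. We claim that for $0\le s<4m$
\begin{equation}\label{f:claim}
 \dim_{\F_p}\cZ_T(s)\le\dim_{\F_p}\cZ_T(s-m/4)+2\ell m^2n\,.
\end{equation}

Consider the matrix whose columns are the functions $\omega f_{j-1}^m\,\partial^iw_{j-1}/w_{j-1}$, $\omega\in\Omega$, $0\le i<m$, evaluated on $\Gamma_{j-1}$. By the induction hypothesis it has a non--singular $mn\times mn$ submatrix $\mathsf{A}$. By (b) its entries are polynomials and $\deg\det\mathsf{A}\le2\ell m^2n$.

Take a relation in $\cZ_T(s)$ and write $c_r=\sum_{\omega\in\Omega}c_{r,\omega}(x,y_j)\,\omega$. Fix $a\in A_j$, put $z=x+a$, and let $\cO\subset\K$ be the ring of functions regular at $z=0$. For $\omega\in\Omega$ define the operator
\[
 \Lambda_\omega v=z^s\varphi(z)\sum_{r=0}^sc_{r,\omega}(x,a)\,\partial^r\!\left(\frac{v}{\varphi(z)}\right)=\sum_{i\ge0}\lambda_{i,\omega}\,\partial^iv\,.
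\]
The coefficients $\lambda_{i,\omega}$ are given by the Leibniz rule and depend $\F_p$--linearly on the relation. Since $\varphi\,\partial^{r-i}(1/\varphi)$ has a pole of order at most $r-i\le s-i$ at $z=0$, we have
\begin{equation}\label{f:lambda}
 \lambda_{i,\omega}\in z^i\cO\,.
\end{equation}
The relation says that $\sum_\omega\omega\,\Lambda_\omega w_{j-1}=0$ on $\Gamma_{j-1}$. At each point of $\Gamma_{j-1}$ the values of $w_{j-1}$ and $f_{j-1}$ are units of $\cO$, by our choice of the sets $A_i$. In view of \eqref{f:lambda}, the vector
\begin{equation}\label{f:vector}
 (\lambda_{i,\omega})_{i<m,\ \omega\in\Omega}\ \bmod z^m
\end{equation}
lies in the kernel of $\mathsf{A}$ acting on $(\cO/z^m\cO)^{mn}$. The Smith normal form shows that the $\F_p$--dimension of this kernel is at most the order of vanishing of $\det\mathsf{A}$ at $x=-a$. Summing over $a\in A_j$, we find a subspace of $\cZ_T(s)$ of codimension at most $2\ell m^2n$ on which the vectors \eqref{f:vector} vanish for all $a\in A_j$. To prove \eqref{f:claim} we show that this subspace lies in $\cZ_T(s-m/4)$.

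For a relation in this subspace we have $\Lambda_\omega\cO\subseteq z^m\cO$ for every $a$ and $\omega$. Apply this to $v=z^i(z+1)^{p-1-t}$, for which $v/\varphi(z)=z^{i-t}$. We get
\[
 \sum_{r=r_0}^s(i-t)_r\,z^{s-r}c_{r,\omega}(x,a)\equiv0\pmod{z^{m/2}}\,,\qquad 0\le i<m/2\,.
\]
Here $r_0=\max\{0,s-m/2+1\}$; the terms with $r<r_0$ are divisible by $z^{m/2}$ and have been omitted. Now $(i-t)_r=(i-t)_{r_0}(i-t-r_0)_{r-r_0}$. The first factor is non--zero in $\F_p$, since $t\in[p/4,3p/4]$ and $i,r_0<4m\le p/64$. After dividing by it, the left--hand side is a polynomial in $i$ of degree less than $m/2$, with coefficients in the $\F_p$--space $\cO/z^{m/2}\cO$. It vanishes at $m/2$ points of $\F_p$, so it is zero. The polynomials $(i-t-r_0)_{r-r_0}$ have distinct degrees, and hence $z^{m/2}$ divides $z^{s-r}c_{r,\omega}(x,a)$ for each $r$.

Thus, if $r>s-m/4$, then $(x+a)^{m/4}$ divides $c_{r,\omega}(x,a)$ for all $a\in A_j$. Since $m\ge8D$, we have
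\[
 (k-D)(m/4-D)\ge km/16=DT\,,
\]
and Lemma \ref{l:Wronskian} gives $c_{r,\omega}=0$. This proves \eqref{f:claim}. Applying it sixteen times, starting from $s=4m-1$, we obtain
\begin{equation}\label{f:upper}
 \dim_{\F_p}\cZ_T\le32\ell m^2n\,.
\end{equation}

\smallskip
{\it Step 3. The choice of $\Omega_j$.}
By \eqref{f:lower} and \eqref{f:upper},
\[
 \dim_\K\cZ\le64\ell m^2nD/T=mnD/\ell\,.
\]
Let $\mathcal{G}$ be the $\K$--space of the coefficients $c_{2m-1}$ of the relations of order less than $2m$. Differentiating a relation raises its order by one and keeps its leading coefficient. Hence $\mathcal{G}$ contains the leading coefficient of every non--zero relation of order less than $2m$. For the same reason, every non--zero element of $\mathcal{G}$ is a leading coefficient in each of the orders $2m,\dots,4m-1$. It follows that $2m\dim_\K\mathcal{G}\le\dim_\K\cZ$, so $\dim_\K\mathcal{G}\le nD/2\ell$.

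Choose $\Omega_j\subseteq\Omega^*$ spanning a complement to $\mathcal{G}$. Then $|\Omega_j|\ge(1-1/2\ell)nD$, and no non--zero relation of order less than $2m=m_j$ has all its coefficients in the span of $\Omega_j$. This completes the induction.
\end{proof}

As in \cite[Sections 3.4 and 3.5]{Cochrane}, one identity on $\Gamma$ generates many others. We show that it generates too many.

\begin{lemma}\label{l:indep}
If $P\in\cP_d$ and $U\in\cU(d,J)$ coincide on $\Gamma$, then $P=0$.
\end{lemma}

\begin{proof}
Suppose that $P\ne0$. As $d\le k$, the polynomial $P$ does not vanish on all of $\Gamma$, so $U\ne0$. By (b) we have $U=P_1w/f^J$ with a non--zero $P_1\in\cP_{d+2J}$. Hence, along each linear factor of $f$, the function $F=U-P$ has a pole of order between $p/4-J-d>0$ and $3p/4+J$. By (c) and \eqref{cond:param}, each of the first $M-J$ differentiations raises all these orders by one.

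The spaces
\[
 \mathcal{W}_i=\sum_{r<i}\cP_{D-d}\,\partial^rF\,,\qquad 0\le i\le M-J\,,
\]
lie in $\cP_D+\cU(D,M)$, and their elements vanish on $\Gamma$. Let $i<M-J$, and suppose that $P_2\in\cP_{D-d}$ and $P_2\,\partial^iF\in\mathcal{W}_i$. Comparing the orders of the poles, we see that each linear factor of $f$ divides $P_2$. So $P_2\in f\cP_{D-d-2}$. Consequently, $\dim_\K\mathcal{W}_{M-J}\ge(M-J)\eta(D-d)$.

Now Lemmas \ref{l:small} and \ref{l:growth} give
\[
 \tfrac12MD^{\ell-1}\le2D^\ell+M\eta(D)-(M-J)\eta(D-d)\,.
\]
By the mean value theorem, $\eta(D)-\eta(D-d)\le2\ell^2dD^{\ell-2}$. Hence
\[
 M/2\le2D+2\ell J+2\ell^2Md/D\,.
\]
By \eqref{f:param}, each term on the right is at most $M/8$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:count}]
Let $B$ be the set counted in \eqref{f:count}. Put $d=2V$ and define $\ell$ by
\[
 2^\ell\le\sqrt{p/(dL)}<2^{\ell+1}\,.
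\]
Since $V\le\sqrt p$ and $p$ is large, we have $2\le\ell\le L/2$ and $J\le2p^{3/4}$. Also,
\[
 2\ell k=2^{16}\ell^5V\le2^{11}L^5V\le K\,.
\]
So conditions \eqref{cond:param} hold.

Let $N=d^\ell$. Form a matrix over $\K$ with rows indexed by $\Gamma$. Its first $N$ columns are the values of the monomials $\omega\in\cP_d$. The other columns are a basis of the image of $\cU(d,J)$ in $\K^\Gamma$, chosen among the functions $\omega\,\partial^rw$, $r<J$. By Lemma \ref{l:small} there are at most $N(2+2\ell2^\ell)$ columns in all, and by Lemma \ref{l:indep} they are linearly independent.

Multiply each row by the corresponding value of $f^J/w$. By (b) all entries become polynomials in $x$. Their degrees are at most $2\ell J+\ell p$ in the first $N$ columns and at most $2\ell J$ in the others. Let $\Delta\in\F_p[x]$ be a non--zero maximal minor. Then
\begin{equation}\label{f:degree}
 \deg\Delta\le N\ell p+2\ell JN(2+2\ell2^\ell)\le N\ell p+8\ell^22^\ell JN\,.
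\end{equation}

We claim that $\Delta$ vanishes to order at least $NJ/2$ at each $b\in B$. Put
\[
 Z_i=\{a\in A_i ~:~ \chi(b+a)\ne\chi(b+a+1)\}\,.
\]
Each such $a$ gives a change in $\{b,\dots,b+K-1\}$, so $\sum_i|Z_i|<V=d/2$. Consider the polynomials $P\in\cP_d$ with coefficients in $\F_p$ which are divisible by $\prod_i\prod_{a\in Z_i}(y_i-a)$. They form an $\F_p$--space of dimension $\prod_i(d-|Z_i|)\ge N/2$. A change of basis over $\F_p$ in the first $N$ columns multiplies $\Delta$ by a non--zero constant. So we may assume that at least $N/2$ of these columns come from such polynomials $P$. Replace each of these $P$ by
\begin{equation}\label{f:column}
 P\cdot\left(1-\sum_{r=0}^{J-1}\frac{(b-x)^r}{r!}\,\partial^rw\right)\,.
\end{equation}
We have subtracted an element of $\cU(d,J)$, so $\Delta$ is unchanged.

At a point of $\Gamma$ with $y_i\in Z_i$ for some $i$, the value of \eqref{f:column} is zero. At any other point, \eqref{f:phi} shows that $w$ becomes a rational function of $x$ which is regular at $b$ and equals $1$ there. For such a function the sum in \eqref{f:column} is congruent to $1$ modulo $(x-b)^J$. This is Taylor's formula, which is valid as $J<p$. Hence, after multiplication by $f^J/w$, the new columns consist of polynomials divisible by $(x-b)^J$. All other entries are polynomials, and the claim follows.

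Comparing with \eqref{f:degree}, we obtain
\[
 |B|\le\frac{2\ell p}{2^\ell d}+16\ell^22^\ell\ll L^{3/2}\sqrt{p/V}\,,
\]
which is \eqref{f:count}.
\end{proof}

\section{Concluding remarks}

Theorem \ref{t:count} is special to prime fields. In the field with $q=p^2$ elements the quadratic character equals $1$ on $\F_p^*$. So each of the $\sqrt q$ points $b\in\F_p$ begins an interval with at most three runs, and the analogue of \eqref{f:count} fails. In particular, Theorem \ref{t:count} is not a formal consequence of the Weil bound. Our proof uses primality in (c), in Lemma \ref{l:Wronskian}, in Step 2 of Lemma \ref{l:growth} and in Taylor's formula, where orders and degrees must stay below the characteristic.

It is also easy to see why the method leaves \eqref{f:Burgess} untouched. Working with $K$ shifts shortens the range of the dilations by a factor $K$, while \eqref{f:count} returns only $K^{1/2}$, up to logarithms. For an interval with $V$ runs the loss of a factor $V$ is already present in the classical argument, and this is where we gain. For a single run one would need to replace $K^{1/2}$ by $K^{1+c}$ with some $c>0$.

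Finally, the exponent in Theorem \ref{t:pairs} is limited by the small saving in \eqref{f:Burgess_sum} for intervals of length near $p^{1/3}$. If the sum of $\chi$ over $I$ were known to be $O_\eps(|I|^{1/2}p^\eps)$, the same proof would give the exponent $2/7+\eps$. Any exponent below $1/4$ would improve \eqref{f:Burgess}.

\end{document}
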